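\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,bm}
\usepackage{hyperref}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\vel}{\bm{v}}
\newcommand{\ee}{\bm{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\Rey}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Compressible flow past an obstacle]{Existence analysis of stationary
compressible flows past an obstacle at arbitrary Mach and Reynolds numbers}
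\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The steady barotropic compressible Navier--Stokes equations in the exterior of a
three-dimensional obstacle are shown to have a weak solution for arbitrary values of
the velocity and of the positive density at infinity. This is a compressible
counterpart of Leray's theorem of 1933. The pressure is an increasing function of the
density which, for large densities, grows at least like a sufficiently high power; a
cold pressure with an arbitrarily small coefficient is enough. The main step is an a
priori bound for the drag. It follows from a weighted energy estimate whose exponent
does not depend on the Mach or Reynolds number. The weight is a small power of the
Bernoulli function, averaged over the variable length at which the local Reynolds
number equals one. For pressures growing only like $\rho^{5/3}$, flows with an
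arbitrary prescribed drag are constructed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the steady flow of a viscous compressible fluid past a rigid body. For an
incompressible fluid in three dimensions, Leray \cite{Ler33} proved that such a flow
exists for every speed of the oncoming stream. For compressible fluids, the
large-data theory has mainly been developed in closed containers. There it has
reached the heat-conducting reacting mixtures of Bul\'{\i}\v{c}ek, J\"ungel,
Pokorn\'y, and Zamponi \cite{BJPZ22}, whose pressure is the sum of a physical part and
a power of the density, the cold pressure. In a container, the balances of energy and
entropy bound the velocity. In an oncoming stream they do not, since the energy is
supplied by the work against the unknown drag. We bound the drag for a barotropic
fluid with a pressure of the same type, provided that the power is large, and obtain
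a flow for every speed.

\subsection{Balance equations}

Let $K\subset\R^3$ be the obstacle and $\Omega=\R^3\setminus K$. The density $\rho$
and the velocity $\vel$ solve
\begin{align}
  \diver(\rho\vel)&=0\quad\mbox{in }\Omega,\label{1.mass}\\
  \diver(\rho\vel\otimes\vel-\St)+\na p(\rho)&=\bm0\quad\mbox{in }\Omega,\label{1.mom}
\end{align}
together with the conditions
\begin{equation}\label{1.bc}
  \vel=\bm0\ \mbox{ on }\pa\Omega,\qquad
  \vel\to U\ee,\quad\rho\to\rho_\infty\ \mbox{ as }|x|\to\infty.
\end{equation}
Here $\ee$ is a fixed unit vector, $U\ge0$ is the speed of the stream, and
$\rho_\infty>0$ is its density.

\subsection{Notation}

We write $(\na\vel)_{ij}=\pa_jv_i$ and $(\bm a\otimes\bm c)_{ij}=a_ic_j$. The
divergence of a matrix is taken row by row. Balls are denoted by $B(x,r)$, and
$B_r=B(0,r)$. For $x\in\overline\Omega$ and $r>0$, we set
\[
  \Omega(x,r)=\Omega\cap B(x,r),\quad
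  \langle f\rangle_{x,r}=\frac1{|\Omega(x,r)|}\int_{\Omega(x,r)}f\,dy,\quad
  [f]_{s,x,r}=\langle|f|^s\rangle_{x,r}^{1/s}.
\]
The space $X(O)=L^{6/5}(O)+L^6(O)$ carries the usual norm of a sum. It contains
$L^s(O)$ for $6/5\le s\le6$, with an embedding constant independent of $O$.

\subsection{Constitutive equations}

The {\bf pressure} $p$ is a function of the density. The {\bf viscous stress tensor}
is Newtonian, with shear viscosity $\lambda_1$ and bulk viscosity $\lambda_2$:
\[
  \St=\lambda_1\Big(\na\vel+\na\vel^T-\frac23\diver\vel\,\mathbb I\Big)
  +\lambda_2\diver\vel\,\mathbb I.
\]
We also use
\[
  \St_0=\lambda_1\na\vel+\Big(\lambda_2+\frac13\lambda_1\Big)\diver\vel\,\mathbb I,
  \qquad \lambda=\lambda_2+\frac43\lambda_1 .
\]
Then $\St_0:\na\vel\ge\lambda_1|\na\vel|^2$ pointwise, and $\diver(\St-\St_0)=\bm0$ in
$\R^3$ whenever $\vel\in H^1_\loc(\R^3;\R^3)$.

\subsection{Hypotheses}

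The following assumptions are in force throughout the paper.
\begin{itemize}
\item[(H1)] {\it Domain:} $K$ is the closure of a nonempty bounded open set with smooth
boundary, and $\Omega$ is connected. The unit of length is chosen such that
$K\subset B_1$.
\item[(H2)] {\it Data:} $\lambda_1>0$, $\lambda_2\ge0$, and $\rho_\infty>0$ are
constants.
\item[(H3)] {\it Pressure:} $p\in C^1([0,\infty))$, $p(0)=0$, $p'>0$ on $(0,\infty)$, and
$\liminf_{\rho\to\infty}\rho^{-5/3}p(\rho)>0$.
\end{itemize}

\subsection{Solution concept and main results}

Fix $\bm\Phi\in C_0^\infty(B_2;\R^3)$ with $\diver\bm\Phi=0$ and $\bm\Phi=\ee$ in
$B_1$. The {\em drag} is
\begin{equation}\label{1.drag}
  \F=\int_\Omega(\rho\vel\otimes\vel-\St):\na\bm\Phi\,dx.
\end{equation}
For a smooth solution, this is the component along $\ee$ of the force exerted by the
fluid on $K$.

\begin{definition}[Weak solutions]\label{def.weak}
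A pair $\rho\in L^2_\loc(\R^3)$, $\vel\in H^1_\loc(\R^3;\R^3)$, with $\rho\ge0$ and
both functions vanishing a.e.\ in $K$, is a {\em weak solution with speed $U$} if
\eqref{1.mass} holds in $\mathcal D'(\R^3)$, \eqref{1.mom} holds in
$\mathcal D'(\Omega)$, the conditions at infinity hold in the form
\begin{equation}\label{1.inf}
  \na\vel\in L^2(\R^3),\quad \vel-U\ee\in L^6(\R^3),\quad
  p(\rho)-p(\rho_\infty)\in X(\Omega),
\end{equation}
and the energy inequality is satisfied:
\begin{equation}\label{1.ei}
  \int_\Omega\St:\na\vel\,dx\le U\F.
\end{equation}
\end{definition}

Weak solutions are renormalized, by Lemma \ref{lem.ren}. Conditions \eqref{1.inf} and
(H3) imply that $\rho-\rho_\infty\in L^2(\Omega)+L^6(\Omega)$. The tensor $\St$ may be
replaced by $\St_0$ in \eqref{1.mom}, \eqref{1.drag}, and \eqref{1.ei}, and we do so in
the proofs.

\begin{theorem}[Existence for every speed]\label{thm.main}
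Let (H1)--(H3) hold. There is a number $\gamma_0<\infty$, depending only on $\Omega$
and $\lambda_2/\lambda_1$, with the following property. If
\begin{equation}\label{1.stiff}
  \liminf_{\rho\to\infty}\frac{\rho p'(\rho)}{p(\rho)}>\gamma_0,
\end{equation}
then \eqref{1.mass}--\eqref{1.bc} has a weak solution for every $U>0$. Moreover, for
every $U_0>0$, the drag and $\|\na\vel\|_{L^2(\Omega)}$ are bounded uniformly over all
weak solutions with speed $U\in[0,U_0]$.
\end{theorem}

Neither the Mach number $U/\sqrt{p'(\rho_\infty)}$ nor the Reynolds number
$\rho_\infty U/\lambda_1$ is restricted. Without \eqref{1.stiff}, we prove the following
result, which includes the monatomic gas $p=a\rho^{5/3}$.

\begin{theorem}[Existence for every drag]\label{thm.drag}
Let (H1)--(H3) hold.

{\rm(i)} For every $F_0>0$, there exist $U>0$ and a weak solution with speed $U$ and
drag $\F=F_0$.

{\rm(ii)} Let $U>0$ be arbitrary and let $\lambda_2/\lambda_1$ be fixed. If $\lambda_1$
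is sufficiently large, there exists a weak solution with speed $U$.
\end{theorem}

\begin{remark}[Discussion of the pressure law]\rm
Condition \eqref{1.stiff} says nothing about $p$ on any bounded range of densities. It
holds for
\[
  p=a\rho^\gamma,\qquad p=a\rho^{7/5}+\kappa\rho^\gamma,\qquad p=a\rho+\kappa\rho^\gamma
\]
with $\gamma>\gamma_0$ and arbitrary $a,\kappa>0$. The last law is the isothermal
one-component form of the model pressure in \cite{BJPZ22}. The value of $\gamma_0$
given by the proof is large, and we do not compute it. We do not know whether
Theorem \ref{thm.main} holds for the pure laws $a\rho^{7/5}$ and $a\rho^{5/3}$. Heat
conduction and mixtures are not treated here.
\end{remark}

\subsection{Key ideas of the proof}

Let $p=\rho^\gamma$, $\lambda_1=1$, and $E_0=\|\na\vel\|_{L^2}^2$. The energy inequality
gives $E_0\le U\F$, so it suffices to bound $\F$ sublinearly in $E_0$. By scaling,
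$|\vel|^2$ may be of order $E_0$ near the obstacle, and $\rho$ of order
$E_0^{1/(\gamma-1)}$. This suggests only $\F\lesssim E_0^{\gamma/(\gamma-1)}$, which is
superlinear for every $\gamma$. Hopf's choice of $\bm\Phi$ \cite{Hop41} yields a small
constant in front of the convective term, but it does not lower the exponent.

We gain a power from the local energy balance
\[
  \diver(\rho H\vel-\St_0^T\vel)=-\St_0:\na\vel,\qquad
  H=\frac12|\vel|^2+\frac{\gamma}{\gamma-1}\rho^{\gamma-1}.
\]
If this equation is multiplied by a function of the Bernoulli function $H$, the
inviscid flux drops out. However, $\na H$ then appears, and $\na\rho$ is not
controlled. We therefore replace $H$ in the multiplier by an average $b$ over a length
$\ell=\ell(x)$. Let $\Rey\sim\ell\rho|\vel|$ be the Reynolds number at this length. In
an averaged sense, the momentum balance gives
\[
  |\na b|\lesssim\Big(1+\frac1{\Rey}\Big)|\vel||\na\vel|,\qquad
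  \rho|H-b|\lesssim(1+\Rey)|\na\vel|.
\]
We choose $\ell(x)$ such that $\Rey=1$. Then the density disappears from both bounds,
and the multiplier $b^q$ leads to
\[
  \int_\Omega b^q|\na\vel|^2dx\le Cq\int_\Omega b^q|\na\vel|^2dx
  +\mbox{lower-order terms},
\]
with $C$ independent of the solution and of the pressure law. For small $q$, the first
term on the right is absorbed. This improves the bound for $b$ near the obstacle by a
fixed power of $E_0$, which outweighs the factor $E_0^{1/(\gamma-1)}$ when $\gamma$ is
large.

Solutions are constructed on large tori with the obstacle removed. The flow is driven
by a uniform force of total size at most $F_0$, which is switched off when the mean
speed reaches $U_0$. The dissipation is then at most $U_0F_0$. In the limit, either the
speed equals $U_0$ or the drag equals $F_0$, and the drag bound excludes the second
case for large $F_0$. Thus the weighted estimate is needed for exact solutions only.

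\subsection{State of the art and originality of the paper}

For the incompressible exterior problem, see \cite{Gal11,Ler33}. Steady compressible
flows past a body were constructed for small data by Matsumura and Nishida
\cite{MaNi89} and by Novotn\'y and Padula \cite{NoPa97}. The large-data theory started
with Lions \cite{Lio98}. In bounded domains, it now covers all adiabatic exponents
larger than one \cite{PlWe15}, heat-conducting fluids \cite{KPPS25,MPZ18}, and mixtures
\cite{BJPZ22}. Weak solutions in exterior domains are studied in
\cite[Chapter 6]{Lio98} and \cite[Chapter 4]{NoSt04}. To our knowledge, the available
large-data results for the stationary exterior problem concern a fluid at rest at
infinity, and no existence theorem for \eqref{1.mass}--\eqref{1.bc} with large $U$ was
known for any power law.

Hard-sphere pressure laws, which bound the density in advance, are used for steady
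flows in bounded domains in \cite{FeNo18,GuPo26}; the first of these papers admits
inflow and outflow. Recent progress on low adiabatic exponents \cite{LiZh26} concerns
the time-dependent problem, where the initial energy provides the basic bounds.

Several of our tools have predecessors. The Bernoulli function is central in the
theory of steady incompressible flows \cite{FrRu94,GiWe78,KPR15}, where it satisfies a
maximum principle; no such principle is available to us. Small powers of $|\vel|$ are
used as multipliers for time-dependent compressible flows in \cite{Hof95,MeVa07}. The
length $\ell(x)$ is analogous to the critical radius function for Schr\"odinger
operators \cite{She95}. Prescribing the force instead of the speed is familiar from
the steady fall of a body in an incompressible fluid \cite{Ser87,Wei73}. The
compactness of the density relies on the effective viscous flux of Lions \cite{Lio98}
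and the truncations of Feireisl \cite{Fei01}. The new ingredient is the averaging of
the Bernoulli function at unit local Reynolds number, together with the weighted
estimate and the drag bound that follow from it.

\medskip
Section \ref{sec.aux} contains auxiliary results. The drag bound is proved in
Section \ref{sec.est}. Approximate solutions are constructed in
Section \ref{sec.scheme}, and Section \ref{sec.comp} contains the limit passage and the
proofs of both theorems. Two known results are recalled in the Appendix.

\section{Auxiliary results}\label{sec.aux}

For integers $n\ge3$, we set $Q_n=(-n,n)^3$ and $O_n=Q_n\setminus K$.

\begin{lemma}[Scale-invariant inequalities]\label{lem.geo}
There are constants $C,\Lambda\ge1$, depending only on $\Omega$, such that the
following holds for all $x\in\overline\Omega$, $r>0$, and $n\ge3$.

{\rm(i)} $|\Omega(x,r)|\ge r^3/C$.

{\rm(ii)} If $f\in H^1_\loc(\R^3)$ and $\na f=\bm0$ a.e.\ in $K$, then
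$[f-\langle f\rangle_{x,r}]_{6,x,r}\le Cr[\na f]_{2,x,r}$.

{\rm(iii)} If $\pi,\mathbb T\in L^{6/5}_\loc(\overline\Omega)$ and
$\na\pi=\diver\mathbb T$ in $\Omega$, then
\[
  [\pi-\langle\pi\rangle_{x,r}]_{2,x,r}\le C[\mathbb T]_{2,x,\Lambda r}.
\]

{\rm(iv)} If $\pi,\mathbb T\in L^{6/5}(O_n)$, $\na\pi=\diver\mathbb T$ in $O_n$, and $c$
is the mean of $\pi$ over $O_n$, then $\|\pi-c\|_{X(O_n)}\le C\|\mathbb T\|_{X(O_n)}$.
\end{lemma}

\begin{proof}
Part (i) holds since $\pa\Omega$ is smooth and compact. Part (ii) follows from (i) and
the Sobolev--Poincar\'e inequality on the full ball $B(x,r)$.

The sets $O_n$ and $B_R\setminus K$, $R\ge2$, are John domains with uniform constants.
Indeed, each is the union of the fixed smooth domain $B_2\setminus K$ and a cube or
ball with $\overline{B_1}$ removed. So (iv) follows from \eqref{A.necas}.

For (iii), we apply \eqref{A.necas} on a uniformly John domain $O$ with
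$\Omega(x,r)\subset O\subset\Omega(x,\Lambda r)$. If $B(x,r)$ does not meet $K$, we take
$O=B(x,r)$. If it meets $K$ and $r$ is below a threshold depending on $\Omega$, we take
the part of $\Omega$ inside a boundary coordinate cylinder of size comparable to $r$.
In the remaining case, we take $O=B_{2r+2}\setminus K$.
\end{proof}

The next lemma provides averages that change slowly with the center and the radius.

\begin{lemma}[Maximal averages]\label{lem.max}
Let $s,N\ge1$, let $f\in L^s_\loc(\overline\Omega)$, and assume that
\[
  M(x,r)=\sup_{R\ge r}\Big(\frac rR\Big)^N[f]_{s,x,R}
\]
is finite. Then $M(x,\cdot)$ is continuous, and $M(x,\theta r)\le\theta^NM(x,r)$ for
$\theta\ge1$. If $x,y\in\overline\Omega$ and $|x-y|\le\theta r$ with $\theta\ge1$, then
\begin{equation}\label{2.max}
  C^{-1}\theta^{-N}M(x,\theta r)\le M(y,r)\le C\theta^{3/s}M(x,\theta r),
\end{equation}
where $C$ depends only on $\Omega$, $s$, and $N$.
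\end{lemma}

\begin{proof}
The first two claims follow from the definition and the continuity of
$R\mapsto[f]_{s,x,R}$. For $R\ge\theta r$, we have
\[
  [f]_{s,x,R}\le C[f]_{s,y,2R},\qquad [f]_{s,y,R}\le C[f]_{s,x,2R}.
\]
The first inequality gives the lower bound in \eqref{2.max}. The second one controls
the radii $R\ge\theta r$ in the definition of $M(y,r)$. For $r\le R\le\theta r$, we use
$[f]_{s,y,R}\le C\theta^{3/s}[f]_{s,x,2\theta r}$.
\end{proof}

We next change the pressure by a bounded function, so that it is stiff at all
densities.

\begin{lemma}[Modified pressure]\label{lem.press}
Let $\gamma\ge12$ and $\rho_*\ge1$ be such that $\rho p'(\rho)\ge\gamma p(\rho)$ for
$\rho\ge\rho_*$. Set $p_*=p(\rho_*)$ and
\[
  \widehat p(\rho)=p_*(\rho/\rho_*)^\gamma\ \mbox{ for }\rho\le\rho_*,\qquad
  \widehat p(\rho)=p(\rho)\ \mbox{ for }\rho\ge\rho_*.
\]
Let $\rr$ be the inverse function of $\widehat p$, and let $h(P)=\int_0^Pds/\rr(s)$ be
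the enthalpy as a function of the pressure. Then, for $P,P'\ge0$ and $\theta\ge1$,
\begin{gather}
  \rr(\theta P)\le\theta^{1/12}\rr(P),\qquad h(\theta P)\le\theta h(P),\qquad
  P\le\rr(P)h(P)\le2P,\label{2.p1}\\
  \rr(P)|h(P)-h(P')|\le2|P-P'|,\label{2.p2}\\
  \rr(P)^{\gamma-1}\le\rho_*^\gamma p_*^{-1}h(P).\label{2.p3}
\end{gather}
\end{lemma}

\begin{proof}
The function $\rho^{-\gamma}\widehat p(\rho)$ is nondecreasing. This gives the first
inequality in \eqref{2.p1} and $P\ge p_*(\rr(P)/\rho_*)^\gamma$. Since $\rr$ is
increasing, $h$ is concave, $\rr(P)h(P)\ge P$, and \eqref{2.p2} holds for $P'\ge P$. For
$P'<P$,
\[
  \rr(P)(h(P)-h(P'))\le\int_{P'}^P\Big(\frac Ps\Big)^{1/12}ds\le\frac{12}{11}(P-P').
\]
The remaining inequalities follow from these facts.
\end{proof}

\begin{lemma}[Effective viscous flux]\label{lem.eff}
Let $O\subset\R^3$ be open and $1<s<6/5$. Suppose that $(\vel_n)$, $(\bm m_n)$, and
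$(\pi_n)$ are bounded in $H^1_\loc(O)$, $L^{3/2}_\loc(O)$, and $L^{6/5}_\loc(O)$,
respectively, and that
\[
  \diver\bm m_n\quad\mbox{and}\quad
  \diver\big(\vel_n\otimes\bm m_n-\St_0(\na\vel_n)\big)+\na\pi_n
\]
are precompact in $W^{-1,s}_\loc(O)$. Then $\Pi_n=\pi_n-\lambda\diver\vel_n$ is
precompact in $L^s_\loc(O)$.
\end{lemma}

\begin{proof}
We work on a ball compactly contained in $O$. There, $(\vel_n)$ is precompact in $L^t$,
where $1/t=1/s-2/3>1/6$. For smooth $\bm u$, the sequence
$\diver(\bm u\otimes\bm m_n)=(\na\bm u)\bm m_n+\bm u\diver\bm m_n$ is precompact in
$W^{-1,s}$, while
$\|(\vel_n-\bm u)\otimes\bm m_n\|_{L^s}\le C\|\vel_n-\bm u\|_{L^t}$. Hence
$\diver(\vel_n\otimes\bm m_n)$ is precompact in $W^{-1,s}$. Since
$\diver\diver\St_0(\na\vel_n)=\lambda\Delta\diver\vel_n$, the sequence $\Delta\Pi_n$ is
precompact in $W^{-2,s}$. Interior elliptic estimates finish the proof.
\end{proof}

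\section{A priori estimates}\label{sec.est}

This section is concerned with the following bound.

\begin{proposition}[Estimate for the drag]\label{prop.drag}
There exists $\gamma_0$, depending only on $\Omega$ and $\lambda_2/\lambda_1$, such that
\eqref{1.stiff} implies the following. For every $U_0>0$, there is a constant $F_*$
such that all weak solutions with speed $U\in[0,U_0]$ satisfy
$\F+\|\na\vel\|_{L^2(\Omega)}^2\le F_*$.
\end{proposition}

Replacing $\rho$ by $\rho/\lambda_1$ and $p$ by $p(\lambda_1\,\cdot)/\lambda_1$, we may
assume that $\lambda_1=1$. This changes neither the ratio of the viscosities nor the
left-hand side of \eqref{1.stiff}. We suppose that $p$ satisfies the assumption of
Lemma \ref{lem.press} for some $\gamma\ge12$, and we fix a weak solution with speed
$U\le U_0$.

It is important to distinguish two kinds of constants. {\em In this section, $C$
depends only on $\Omega$ and $\lambda_2/\lambda_1$, whereas $A$ may also depend on $p$,
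$\gamma$, $\rho_*$, $\rho_\infty$, and $U_0$.} Neither depends on the solution.

We introduce
\[
  w=(1+|\vel|^2)^{1/2},\quad \pi=p(\rho)+p_*,\quad \sigma=\pi-\widehat p(\rho),\quad
  H=\frac12w^2+h(\widehat p(\rho)).
\]
Then $|\na w|\le|\na\vel|$, $0\le\sigma\le2p_*$, and $\rho\le\rr(\pi)$. By
\eqref{1.mass} and \eqref{1.mom}, for every constant vector $\bm c$,
\begin{equation}\label{3.mom}
  \na\pi=\diver\big(\St_0-(\vel-\bm c)\otimes\rho\vel\big)\quad\mbox{in }\Omega.
\end{equation}

\subsection{Local energy balance}

\begin{lemma}\label{lem.energy}
For every Lipschitz function $G$ on $\overline\Omega$ with bounded support,
\begin{equation}\label{3.energy}
  \int_\Omega G\,(\St_0:\na\vel-\sigma\diver\vel)\,dx
  =\int_\Omega\big((\rho H+\sigma)\vel-\St_0^T\vel\big)\cdot\na G\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Since $\gamma\ge12$, we have $\rho\in L^6_\loc$. So $\rho|\vel|^2\in L^2_\loc$, and
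Lemma \ref{lem.geo}(iii) gives $\pi\in L^2_\loc(\overline\Omega)$. Thus $G\vel$ is an
admissible test function in \eqref{1.mom}:
\[
  \int_\Omega\St_0:\na(G\vel)\,dx
  =\int_\Omega\big(\rho\vel\otimes\vel:\na(G\vel)
  +(\widehat p(\rho)+\sigma)\diver(G\vel)\big)dx.
\]
As $\rho\vel\in L^3_\loc$, we may test \eqref{1.mass} with $G$ and with
$G|\vel|^2\in W^{1,3/2}$. This shows that the convective term equals
$\frac12\int_\Omega\rho w^2\vel\cdot\na G\,dx$.

The function $\Psi(\rho)=\rho h(\widehat p(\rho))-\widehat p(\rho)$ is convex and
satisfies $\rho\Psi'-\Psi=\widehat p$ and $0\le\Psi\le\widehat p$. We apply
Lemma \ref{lem.ren} to $\Psi$ continued by its tangent beyond a level $k$, and let
$k\to\infty$ by dominated convergence. This gives
$\diver(\Psi(\rho)\vel)+\widehat p(\rho)\diver\vel=0$ in $\R^3$. Therefore,
\[
  \int_\Omega\widehat p(\rho)\diver(G\vel)\,dx
  =\int_\Omega\rho h(\widehat p(\rho))\,\vel\cdot\na G\,dx,
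\]
and \eqref{3.energy} follows.
\end{proof}

\subsection{The viscous length}

For $x\in\overline\Omega$ and $r>0$, we define
\begin{gather*}
  g(x,r)=\sup_{R\ge r}\frac rR[\na\vel]_{2,x,R},\qquad
  V(x,r)=\sup_{R\ge r}\Big(\frac rR\Big)^2[w]_{6,x,R},\\
  P(x,r)=\sup_{R\ge r}\Big(\frac rR\Big)^5[\pi]_{1,x,R}.
\end{gather*}
These quantities are finite by \eqref{1.inf}. The {\em local Reynolds number} is
\[
  \Rey(x,r)=r\,\rr(P(x,r))\,V(x,r).
\]
By Lemma \ref{lem.max} and \eqref{2.p1}, for $\theta\ge1$ and $|x-y|\le\theta r$,
\begin{equation}\label{3.Re}
  \Rey(x,\theta r)\le\theta^4\Rey(x,r),\qquad
  \Rey(y,r)\le C\theta^{-1/4}\Rey(x,\theta r).
\end{equation}
Here we used $1+\frac5{12}+2\le4$ and $-1+\frac3{12}+\frac12=-\frac14$. In particular,
$\Rey(x,r)\to0$ as $r\to0$. Moreover, $\Rey(x,r)\ge r$, since $V\ge1$ and
$\rr(P)\ge\rho_*\ge1$. By continuity, we can choose for each $x\in\overline\Omega$ a
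length $\ell(x)\in(0,1]$ with $\Rey(x,\ell(x))=1$. We do not need $\ell$ to be
measurable.

We write $g(x)$, $V(x)$, $P(x)$ for the values at $r=\ell(x)$. Thus
\begin{equation}\label{3.one}
  \ell(x)\,\rr(P(x))\,V(x)=1.
\end{equation}
The averaged Bernoulli function is
\[
  \beta(x)=\frac12V(x)^2+h(P(x)).
\]

\begin{lemma}[Slow variation]\label{lem.slow}
Let $x,y\in\overline\Omega$, $\theta\ge1$, and $|x-y|\le\theta\ell(x)$. Then
\begin{gather}
  C^{-1}\theta^{-15}\ell(x)\le\ell(y)\le C\theta\ell(x),\label{3.slow1}\\
  C^{-1}\theta^{-100}Z(x)\le Z(y)\le C\theta^{100}Z(x)
  \quad\mbox{for }Z\in\{g,V,P,\beta\}.\label{3.slow2}
\end{gather}
Furthermore, $\limsup_{|x|\to\infty}\beta(x)\le A$.
\end{lemma}

\begin{proof}
If $\ell(y)\le\theta\ell(x)$, then \eqref{3.Re} gives
\[
  1=\Rey(y,\ell(y))\le C\Big(\frac{\ell(y)}{\theta\ell(x)}\Big)^{1/4}\theta^4.
\]
If $\ell(y)>\theta\ell(x)$, we exchange the roles of $x$ and $y$ and obtain
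$1\le C(\ell(x)/\ell(y))^{1/4}$. This proves \eqref{3.slow1}.

Let $R=C\theta\ell(x)\ge\ell(y)$, so that $R/\ell(y)\le C\theta^{16}$. By
Lemma \ref{lem.max},
\[
  P(x)\le C\theta^3P(x,R)\le C\theta^{83}P(y),\qquad
  P(y)\le C\theta^{48}P(x,R)\le C\theta^{53}P(x).
\]
The same argument applies to $g$ and $V$, with exponents at most $25$ and $33$,
respectively. The claim for $\beta$ then follows from \eqref{2.p1}.

If $f\in L^s(\Omega)$ with $s<\infty$, then $\sup_{R\ge1}[f]_{s,x,R}\to0$ as
$|x|\to\infty$. So \eqref{1.inf} implies that $V(x,1)\le2+U_0$ and
$P(x,1)\le p(\rho_\infty)+p_*+1$ for large $|x|$. For such $x$, \eqref{3.Re} yields
$\ell(x)\ge1/A$, and \eqref{2.max} yields $\beta(x)\le A$.
\end{proof}

At the length $\ell(x)$, convection is no stronger than viscosity. This is used in
the next lemma.

\begin{lemma}[Oscillation at the viscous length]\label{lem.osc}
For $x\in\overline\Omega$ and $\ell=\ell(x)$,
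\[
  [\rho]_{6,x,\ell}\le C\rr(P(x)),\quad
  [w-V(x)]_{6,x,3\ell}\le C\ell g(x),\quad
  [\pi-P(x)]_{2,x,3\ell}\le Cg(x).
\]
\end{lemma}

\begin{proof}
We omit $x$ in the averages. By \eqref{2.p1}, we have
$\rho^6\le\rr(P')^6(1+\pi/P')$ for all $P'>0$. The choice $P'=P(x,R)$ gives
\begin{equation}\label{3.rho}
  [\rho]_{6,R}\le C\rr(P(x,R))\quad\mbox{for all }R>0.
\end{equation}
Let $R=\theta\ell$ with $\theta\ge1$. By Lemma \ref{lem.geo}(ii),
\[
  [w-\langle w\rangle_R]_{6,R}\le CRg(x,R)\le C\theta^2\ell g(x).
\]
We apply Lemma \ref{lem.geo}(iii) to \eqref{3.mom} with
$\bm c=\langle\vel\rangle_{\Lambda R}$. Using \eqref{3.rho} and \eqref{3.Re}, we find
that
\begin{align*}
  [\pi-\langle\pi\rangle_R]_{2,R}
  &\le C[\na\vel]_{2,\Lambda R}
  +C[\rho]_{6,\Lambda R}[\vel]_{6,\Lambda R}[\vel-\bm c]_{6,\Lambda R}\\
  &\le Cg(x,R)\big(1+\Rey(x,R)\big)\le C\theta^5g(x).
\end{align*}
We compare the means over successive radii with ratio at most two and sum the
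resulting geometric series. This gives, for all $\theta\ge1$,
\begin{equation}\label{3.chain}
  [w-\langle w\rangle_\ell]_{6,\theta\ell}\le C\theta^2\ell g(x),\qquad
  [\pi-\langle\pi\rangle_\ell]_{2,\theta\ell}\le C\theta^5g(x).
\end{equation}
The powers of $\theta$ are those in the definitions of $V$ and $P$. Hence,
\[
  0\le V(x)-\langle w\rangle_\ell\le C\ell g(x),\qquad
  0\le P(x)-\langle\pi\rangle_\ell\le Cg(x).
\]
We conclude by taking $\theta=3$ in \eqref{3.chain}.
\end{proof}

\subsection{The regularized Bernoulli function}

By Vitali's covering lemma, there are countably many points $x_i\in\overline\Omega$
such that, with $\ell_i=\ell(x_i)$, the balls $B(x_i,\ell_i/5)$ are disjoint and the
balls $B(x_i,\ell_i)$ cover $\overline\Omega$. We set $\Omega_i=\Omega(x_i,\ell_i)$ and
write $g_i,V_i,P_i,\beta_i$ for the values at $x_i$.

By Lemma \ref{lem.slow}, if two of the balls $B(x_i,2\ell_i)$ intersect, the
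corresponding values of $\ell,g,V,P,\beta$ agree up to a factor $C$. Hence these balls
form a locally finite family, and each of them meets at most $C$ others. Let
$(\phi_i)$ be a smooth partition of unity on $\overline\Omega$ subordinate to this
family, with $|\na\phi_i|\le C/\ell_i$. We define
\[
  b=\sum_i\phi_i\beta_i,\qquad E_q=\int_\Omega b^q|\na\vel|^2dx.
\]
Lemma \ref{lem.slow} shows that
\begin{equation}\label{3.b}
  C^{-1}\beta\le b\le C\beta\ \mbox{ in }\Omega,\qquad
  C^{-1}\beta_i\le b\le C\beta_i\ \mbox{ in }\Omega_i.
\end{equation}
It also gives a constant $b_*$ with $1\le b_*\le A$ such that $b\le b_*$ outside a
bounded set. This set may depend on the solution. In particular, $b$ is bounded and
$E_q$ is finite.

\begin{lemma}[Local estimates]\label{lem.cell}
For every $i$, we have $|\na b|\le CV_ig_i$ in $\Omega_i$, and
\begin{equation}\label{3.cell}
  \int_{\Omega_i}|\vel|\big(\rho|H-b|+\sigma+|\St_0|\big)dx
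  \le C\ell_i^3V_i(g_i+p_*).
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Omega_i\cap B(x_j,2\ell_j)$. The set $\Omega(z,\min\{\ell_i,\ell_j\})$ lies in
both $\Omega(x_i,3\ell_i)$ and $\Omega(x_j,3\ell_j)$, and its measure is comparable to
theirs. So Lemma \ref{lem.osc} gives $|V_i-V_j|\le C\ell_ig_i$ and $|P_i-P_j|\le Cg_i$.
By \eqref{2.p2} and \eqref{3.one},
\[
  |\beta_i-\beta_j|\le C\ell_iV_ig_i+\frac{Cg_i}{\rr(P_i)}\le C\ell_iV_ig_i.
\]
Since $b-\beta_i=\sum_j\phi_j(\beta_j-\beta_i)$, it follows that
\[
  |b-\beta_i|+\ell_i|\na b|\le C\ell_iV_ig_i\quad\mbox{in }\Omega_i.
\]

Next, we use $\rho=\rr(\widehat p(\rho))$ and \eqref{2.p2} to obtain, in $\Omega_i$,
\[
  \rho|H-b|\le\frac12\rho(w+V_i)|w-V_i|+2|\pi-P_i|+4p_*+C\rho\,\ell_iV_ig_i.
\]
We multiply by $|\vel|\le w$ and average over $\Omega_i$. H\"older's inequality and
Lemma \ref{lem.osc} bound the result by
\[
  C\ell_i\rr(P_i)V_i^2g_i+CV_i(g_i+p_*).
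\]
By \eqref{3.one}, the first term equals $CV_ig_i$. The terms containing $\sigma$ and
$\St_0$ are estimated directly by H\"older's inequality.
\end{proof}

The numbers $g_i$ depend on $\na\vel$ far away from $\Omega_i$. The next lemma shows
that they can nevertheless be summed against the weight $\beta_i^q$.

\begin{lemma}[Summation]\label{lem.sum}
For $0\le q\le1/100$, with $C$ independent of $q$,
\begin{equation}\label{3.sum}
  \sum_i\ell_i^3\beta_i^qg_i^2\le CE_q,\qquad
  \int_{\{b\ge2b_*\}}b^{3(1+q)}dx\le CE_q^3.
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $g$,
\[
  \ell_i^3g_i^2\le C\sum_{l=0}^\infty2^{-5l}\int_{\Omega(x_i,2^l\ell_i)}|\na\vel|^2dy.
\]
Fix $y\in\Omega$ and $l$, and consider the indices $i$ with $|x_i-y|<2^l\ell_i$. For
these, \eqref{3.slow2} and \eqref{3.b} give $\beta_i^q\le C2^{100ql}b(y)^q\le
C2^lb(y)^q$. By \eqref{3.slow1},
\[
  C^{-1}2^{-l}\ell(y)\le\ell_i\le C2^{15l}\ell(y),
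\]
so $\ell_i$ lies in one of at most $C(l+1)$ dyadic intervals. Since the balls
$B(x_i,\ell_i/5)$ are disjoint, each interval accounts for at most $C2^{3l}$ indices.
Therefore,
\[
  \sum_i\ell_i^3\beta_i^qg_i^2\le C\sum_{l=0}^\infty(l+1)2^{-5l+3l+l}E_q\le CE_q.
\]

Lemma \ref{lem.cell} and $V_i^2\le2\beta_i$ now give
$\int_\Omega|\na b^{(1+q)/2}|^2dx\le CE_q$. The function
$(b^{(1+q)/2}-b_*^{(1+q)/2})_+$ has bounded support, and it is at least
$\frac14b^{(1+q)/2}$ where $b\ge2b_*$. The second claim follows from Sobolev's
inequality $\|f\|_{L^6(\Omega)}\le C\|\na f\|_{L^2(\Omega)}$, valid in the exterior
domain $\Omega$ for all $f\in H^1(\Omega)$.
\end{proof}

\subsection{Weighted energy estimate and the drag}

\begin{lemma}[Weighted energy estimate]\label{lem.weight}
There exists $q\in(0,1/100]$, depending only on $\Omega$ and $\lambda_2/\lambda_1$, such
that
\[
  E_q\le A(1+E_0)^{1+2q/3}.
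\]
\end{lemma}

\begin{proof}
By \eqref{3.b}, there is a constant $C_1\ge1$, depending only on $\Omega$ and
$\lambda_2/\lambda_1$, such that $\sup_{\Omega_i}b\le C_1\inf_{\Omega_i}b$ for all $i$.
Let $k\ge2C_1b_*$ and $0<q\le1/100$. The function $G=(b^q-k^q)_+$ is Lipschitz and has
bounded support. Moreover,
\[
  b\na G=\frac q{1+q}\na(b^{1+q}-k^{1+q})_+,
\]
so \eqref{1.mass} gives $\int_\Omega\rho b\vel\cdot\na G\,dx=0$. We may thus replace $H$
by $H-b$ in \eqref{3.energy}. Since $b^q\le k^q+G$ and $\St_0:\na\vel\ge|\na\vel|^2$,
\begin{align*}
  E_q\le k^qE_0&+2p_*\int_{\{b>k\}}b^q|\diver\vel|\,dx\\
  &+q\int_{\{b>k\}}b^{q-1}|\na b||\vel|\big(\rho|H-b|+\sigma+|\St_0|\big)dx.
\end{align*}

Set $Y=\int_{\{b\ge k/C_1\}}b^q\,dx$. By Young's inequality, the second term on the
right is at most $\frac14E_q+Cp_*^2Y$. Let $I$ be the set of those $i$ for which
$\Omega_i$ meets $\{b>k\}$. Then $b\ge k/C_1$ in $\Omega_i$ for $i\in I$, and so
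$\sum_{i\in I}\ell_i^3\beta_i^q\le CY$. By Lemmata \ref{lem.cell} and \ref{lem.sum}, the
last term is at most
\[
  Cq\sum_{i\in I}\ell_i^3\beta_i^{q-1}V_i^2g_i(g_i+p_*)
  \le Cq\sum_{i\in I}\ell_i^3\beta_i^q(g_i^2+p_*^2)\le C_2qE_q+Cp_*^2Y,
\]
where $C_2$ depends only on $\Omega$ and $\lambda_2/\lambda_1$. We fix
$q=\min\{1/100,1/(4C_2)\}$. As $E_q$ is finite, we obtain $E_q\le2k^qE_0+Cp_*^2Y$.

The second estimate in \eqref{3.sum}, used with exponent zero in place of $q$, gives
\[
  Y\le Ck^{q-3}\int_{\{b\ge2b_*\}}b^3dx\le Ck^{q-3}E_0^3.
\]
The choice $k=2C_1b_*+E_0^{2/3}$ yields $Y\le Ck^qE_0$ and completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.drag}]
With $q$ from Lemma \ref{lem.weight}, we set
\[
  \gamma_0=3+\frac3q.
\]
If \eqref{1.stiff} holds, Lemma \ref{lem.press} applies with some $\gamma>\gamma_0>12$.
Let $\gamma'=\gamma/(\gamma-1)$. Lemma \ref{lem.osc} and \eqref{2.p3} give
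\[
  \int_{\Omega_i}\rho|\vel|^2dx\le C\ell_i^3\rr(P_i)V_i^2\le A\ell_i^3\beta_i^{\gamma'}.
\]
The sets $\Omega_i$ that meet $B_2$ are contained in $B_4$. We sum over them and use
H\"older's inequality, \eqref{3.sum}, and Lemma \ref{lem.weight}:
\[
  \int_{\Omega\cap B_2}\rho|\vel|^2dx\le A\int_{\Omega\cap B_4}b^{\gamma'}dx
  \le A(1+E_q)^{\gamma'/(1+q)}\le A(1+E_0)^\vartheta,
\]
where
\[
  \vartheta=\frac{\gamma}{\gamma-1}\cdot\frac{3+2q}{3+3q}>\frac12.
\]
The condition $\gamma>\gamma_0$ is equivalent to $\vartheta<1$. By \eqref{1.drag},
$|\F|\le A(1+E_0)^\vartheta$, while \eqref{1.ei} gives $E_0\le U_0|\F|$. Hence
$E_0+|\F|\le A$.
\end{proof}

\section{The approximate scheme}\label{sec.scheme}

From now on, we assume only (H1)--(H3), and $\lambda_1$ is no longer normalized. We fix
$U_0>0$ and $F_0>0$.

\subsection{Formulation of the approximate equations}

Let $n\ge\max\{3,2\rho_\infty,1/U_0\}$ be an integer. We identify opposite faces of
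$Q_n$ and denote by $D_n$ the resulting torus with $K$ removed. Densities and
velocities on $D_n$ are extended by zero to $K$. We decompose the mean velocity as
\[
  \frac1{|Q_n|}\int_{Q_n}\vel\,dx=U(\vel)\ee+\bm a(\vel),\qquad\bm a(\vel)\cdot\ee=0,
\]
and define a thrust and a spatially constant force by
\[
  \tau(\vel)=F_0\min\big\{1,n(U_0-U(\vel))_+\big\},\qquad
  \bm f(\vel)=\frac{\tau(\vel)}{|Q_n|}\ee-\bm a(\vel).
\]
The work of this force is bounded from above:
\begin{equation}\label{4.work}
  \int_{D_n}\bm f(\vel)\cdot\vel\,dx=\tau(\vel)U(\vel)-|Q_n||\bm a(\vel)|^2\le U_0F_0.
\end{equation}
With $p_n(\rho)=p(\rho)+(\rho-n)_+^3$, the approximate equations in $D_n$ are
\begin{equation}\label{4.app}
  \diver(\rho\vel)=0,\qquad
  \diver(\rho\vel\otimes\vel-\St_0)+\na p_n(\rho)=\bm f(\vel).
\end{equation}

\subsection{Existence of a solution to the approximate equations}

\begin{lemma}\label{lem.app}
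There exist $\vel\in H^1_0(D_n;\R^3)$ and $\rho\ge0$, with $p_n(\rho)\in L^2(D_n)$ and
with mean $\rho_\infty$ over $D_n$, which solve \eqref{4.app} in the sense of
distributions. The first equation holds on the whole torus, and
\begin{equation}\label{4.ei}
  \int_{D_n}\St_0:\na\vel\,dx+|Q_n||\bm a(\vel)|^2\le\tau(\vel)U(\vel).
\end{equation}
\end{lemma}

\begin{proof}
We use the elliptic regularization of \cite[Chapter 4]{NoSt04}. In this proof,
constants may depend on $n$. For $\eps\in(0,1)$, consider
\begin{align}
  \eps(\rho-\rho_\infty)-\eps\Delta\rho+\diver(\rho\vel)&=0,\label{4.e1}\\
  \diver(\rho\vel\otimes\vel)-\frac12\vel\diver(\rho\vel)+\na p_n(\rho)-\bm f(\vel)
  &=\diver\St_0,\label{4.e2}
\end{align}
with $\vel=\bm0$ and the homogeneous Neumann condition for $\rho$ on $\pa K$.

\medskip\noindent{\em Step 1: Fixed point.}
Let $\vel\in C^1(\overline{D_n};\R^3)$ vanish on $\pa K$. The adjoint of the operator in
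\eqref{4.e1} satisfies the maximum principle. Hence \eqref{4.e1} has a unique solution
$\rho\in W^{2,6}$. It is nonnegative, has mean $\rho_\infty$, and depends continuously
on $\vel$. We insert $(\rho,\vel)$ into the left-hand side of \eqref{4.e2} and solve the
resulting Lam\'e system. By $W^{2,6}$ regularity, this defines a continuous compact map
$\mathcal T$ on the space of such $\vel$.

Suppose that $\vel=t\mathcal T(\vel)$ with $t\in[0,1]$. We test \eqref{4.e1} with
$\int_{\rho_\infty}^\rho p_n'(s)(s+\eta)^{-1}ds$ and let $\eta\to0_+$. We do the same
with $p_n'$ replaced by one. This gives
\begin{equation}\label{4.sign}
  \int_{D_n}p_n(\rho)\diver\vel\,dx\le0,\qquad\int_{D_n}\rho\diver\vel\,dx\le0.
\end{equation}
When we test the momentum equation with $\vel$, the first two terms of \eqref{4.e2}
cancel. So \eqref{4.work} yields
\begin{equation}\label{4.en}
  \int_{D_n}\St_0:\na\vel\,dx\le t\int_{D_n}\bm f(\vel)\cdot\vel\,dx\le U_0F_0.
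\end{equation}
Elliptic regularity for \eqref{4.e1} then gives
\[
  \|\rho\|_{W^{1,6}}\le C_\eps(1+\|\rho\vel\|_{L^6})\le C_\eps(1+\|\rho\|_{L^\infty}).
\]
By interpolation with the $L^1$ norm, $\|\rho\|_{W^{1,6}}\le C_\eps$. Regularity for the
Lam\'e system now bounds $\vel$ successively in $W^{2,3/2}$, $W^{2,2}$, and $W^{2,6}$,
uniformly in $t$. The Leray--Schauder theorem provides a solution
$(\rho_\eps,\vel_\eps)$ to \eqref{4.e1}--\eqref{4.e2}.

\medskip\noindent{\em Step 2: Uniform estimates.}
By \eqref{4.en}, $(\vel_\eps)$ is bounded in $H^1$. The first two terms of
\eqref{4.e2} equal $\frac12\diver(\rho\vel\otimes\vel)+\frac12\rho(\na\vel)\vel$, whose
$H^{-1}$ norm is at most $C\|\rho\|_{L^6}$. So Lemma \ref{lem.bog} gives
\[
  \|p_n(\rho_\eps)-c_\eps\|_{L^2}\le C(1+\|\rho_\eps\|_{L^6}),
\]
where $c_\eps$ is the mean of $p_n(\rho_\eps)$. The number $c_\eps$ satisfies the same
bound, because $\rho_\eps\le2\rho_\infty$ on at least half of $D_n$. Since
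$\|\rho_\eps\|_{L^6}^3\le C(1+\|p_n(\rho_\eps)\|_{L^2})$, the pressure is bounded in $L^2$
and the density in $L^6$. Testing \eqref{4.e1} with $\rho_\eps$ gives
$\eps\|\na\rho_\eps\|_{L^2}^2\le C$.

\medskip\noindent{\em Step 3: Limit $\eps\to0$.}
Along a subsequence, $\vel_\eps\rightharpoonup\vel$ in $H^1$,
$\rho_\eps\rightharpoonup\rho$ in $L^6$, and $p_n(\rho_\eps)\rightharpoonup\overline p$
in $L^2$. Since $\eps\na\rho_\eps\to0$ in $L^2$, equation \eqref{4.e1} shows that
$\diver(\rho_\eps\vel_\eps)$ and $\vel_\eps\diver(\rho_\eps\vel_\eps)$ tend to zero in
$W^{-1,s}$ for $1<s<6/5$, and that $\diver(\rho\vel)=0$ on the torus.

By Lemma \ref{lem.eff} and the $L^2$ bounds, $p_n(\rho_\eps)-\lambda\diver\vel_\eps$
converges strongly in $L^{6/5}(D_n)$. Lemma \ref{lem.ren}, applied to the functions
$L_k$ in \eqref{A.Lk}, gives $\int_{D_n}\rho\diver\vel\,dx=0$ as $k\to\infty$. Together
with \eqref{4.sign}, this implies that
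\[
  \limsup_{\eps\to0}\int_{D_n}p_n(\rho_\eps)\rho_\eps\,dx
  \le\int_{D_n}(\overline p-\lambda\diver\vel)\rho\,dx=\int_{D_n}\overline p\,\rho\,dx.
\]
As $p_n$ is strictly increasing, $\rho_\eps\to\rho$ in measure. We can now pass to the
limit in \eqref{4.e2} and in the first inequality of \eqref{4.en} with $t=1$.
\end{proof}

\section{Weak sequential compactness for approximate solutions}\label{sec.comp}

We let $n\to\infty$ and obtain the following alternative.

\begin{proposition}\label{prop.alt}
Let (H1)--(H3) hold and let $U_0,F_0>0$. There exists a weak solution with speed
$U\in[0,U_0]$ and drag $\F\in[0,F_0]$ such that $U=U_0$ or $\F=F_0$. It satisfies
\begin{equation}\label{5.rho}
  \|\rho\|_{L^2(B_2)}\le A_0(1+\lambda+F_0)^{3/5},
\end{equation}
where $A_0$ depends only on $\Omega$, $p$, $\rho_\infty$, $U_0$, and $F_0/\lambda_1$.
\end{proposition}

Let $(\rho_n,\vel_n)$ be given by Lemma \ref{lem.app}. We write $U_n$, $\bm a_n$,
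$\tau_n$, $\bm f_n$ for the associated quantities and set $\pi_n=p_n(\rho_n)$. Below,
$A_0$ denotes constants with the dependence stated in the proposition, and $A$ denotes
constants independent of $n$.

\subsection{Uniform estimates}

If $U_n<0$, then $\tau_n=F_0$, which contradicts \eqref{4.ei}. If $U_n\ge U_0$, then
$\tau_n=0$, so $\vel_n=\bm0$ by \eqref{4.ei}, again a contradiction. Hence
$0\le U_n<U_0$. Set $\bm u_n=\vel_n-U_n\ee-\bm a_n$. By \eqref{4.ei} and the
Sobolev--Poincar\'e inequality on $Q_n$, for large $n$,
\begin{equation}\label{5.v}
  \|\na\vel_n\|_{L^2(Q_n)}+\|\bm u_n\|_{L^6(Q_n)}\le A_0,\qquad
  |\bm a_n|^2\le\frac{U_0F_0}{|Q_n|}\le1.
\end{equation}
We test the momentum equation in \eqref{4.app} with $\ee-\bm\Phi$. Since
$\int_{\R^3}\bm\Phi\,dx=\bm0$, we find that the thrust equals the drag:
\begin{equation}\label{5.tau}
  \tau_n=\int_{\Omega\cap B_2}\big(\rho_n\vel_n\otimes\vel_n-\St_0(\na\vel_n)\big)
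  :\na\bm\Phi\,dx.
\end{equation}

\begin{lemma}[Estimate for the pressure]\label{lem.pn}
Let $c_n$ be the mean of $\pi_n$ over $O_n$. Then $c_n\to p(\rho_\infty)$ and, for large
$n$,
\begin{gather}
  \|\pi_n-c_n\|_{X(O_n)}+\|\rho_n\|_{L^2(B_2)}^{5/3}\le A_0(1+\lambda+F_0),\label{5.p}\\
  \int_{O_n\cap\{|\rho_n-\rho_\infty|>\rho_\infty/2\}}(1+\rho_n^2)\,dx\le A.\label{5.tail}
\end{gather}
\end{lemma}

\begin{proof}
Let $Y=1+\|\pi_n-c_n\|_{X(O_n)}$, which is finite. Splitting $\pi_n-c_n$ into its
$L^{6/5}$ and $L^6$ parts, we obtain for $t>0$
\begin{equation}\label{5.split}
  \int_{\{|\pi_n-c_n|>t\}}|\pi_n-c_n|^{6/5}dx\le C(Y^{6/5}+t^{-24/5}Y^6).
\end{equation}
Integrating over a set of measure one on which $\rho_n\le2\rho_\infty$, we get
$c_n\le A_0Y$. By (H3), $\rho_n\le A_0(1+\pi_n)^{3/5}$. With
$\Sigma=\{|\pi_n-c_n|>Y\}$, it follows from \eqref{5.split} that
\begin{equation}\label{5.dens}
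  \|\rho_n\|_{L^\infty(O_n\setminus\Sigma)}+\|\rho_n\|_{L^2(\Sigma)}\le A_0Y^{3/5}.
\end{equation}

In $O_n$, the momentum equation can be written as
\[
  \na\pi_n=\diver\Big(\St_0(\na\vel_n)+\frac13\bm f_n\otimes x
  -\bm u_n\otimes\rho_n\vel_n\Big).
\]
By \eqref{5.v}, the first tensor is bounded in $L^2$ by $A_0\lambda$, and the second one
is bounded in $L^6$ by $Cn^{3/2}|\bm f_n|\le A_0(1+F_0)$. The third one is at most
$A_0\rho_n(|\bm u_n|+|\bm u_n|^2)$ in absolute value. By \eqref{5.dens}, this is a sum
of four functions whose norms in $L^6$, $L^3$, $L^{3/2}$, and $L^{6/5}$, respectively,
are at most $A_0Y^{3/5}$. Lemma \ref{lem.geo}(iv) gives
\[
  Y\le A_0(1+\lambda+F_0)+A_0Y^{3/5}.
\]
This and \eqref{5.dens} prove \eqref{5.p}.

Any limit point of the bounded sequence $(c_n)$ has the form $p(\overline\rho)$ with
$\overline\rho\ge0$. Let $\eta>0$. Along the corresponding subsequence and for large $n$,
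the quantity $|\pi_n-c_n|$ has a uniform positive lower bound on
$\{|\rho_n-\overline\rho|>\eta\}$. So \eqref{5.split} gives
\[
  \int_{O_n\cap\{|\rho_n-\overline\rho|>\eta\}}(1+\rho_n^2)\,dx\le A_\eta.
\]
Since $\rho_n$ has mean $\rho_\infty$ and $|O_n|\to\infty$, we infer that
$|\overline\rho-\rho_\infty|\le\eta$. Thus $c_n\to p(\rho_\infty)$, and \eqref{5.tail}
follows.
\end{proof}

\subsection{Convergence results based on the uniform estimates}

Along a subsequence, $U_n\to U\in[0,U_0]$, $\tau_n\to\tau\in[0,F_0]$, and
\[
  \vel_n\rightharpoonup\vel\ \mbox{ in }H^1_\loc(\R^3),\quad
  \rho_n\rightharpoonup\rho\ \mbox{ in }L^2_\loc(\R^3),\quad
  \pi_n\rightharpoonup\overline p\ \mbox{ in }L^{6/5}_\loc(\overline\Omega).
\]
If $U<U_0$, then $\tau_n=F_0$ for large $n$. The limits satisfy $\na\vel\in L^2$,
$\vel-U\ee\in L^6$, $\overline p-p(\rho_\infty)\in X(\Omega)$, and \eqref{5.rho}.

Since $\vel_n\to\vel$ strongly in $L^4_\loc$ and $\bm f_n\to\bm0$, equations
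\eqref{1.mass} and \eqref{1.mom} hold with $\overline p$ in place of $p(\rho)$. By
\eqref{5.tau}, $\F=\tau$. Weak lower semicontinuity in \eqref{4.ei} gives
\eqref{1.ei}. To prove Proposition \ref{prop.alt}, it remains to show that
$\overline p=p(\rho)$.

\subsection{Strong convergence of the densities}

In contrast to a bounded domain, we have to exclude that the stream carries
oscillations in from infinity.

\begin{lemma}\label{lem.strong}
Along a subsequence, $\rho_n\to\rho$ a.e.\ in $\Omega$. In particular,
$\overline p=p(\rho)$.
\end{lemma}

\begin{proof}
We may assume that $(\rho_n)$ generates a Young measure $(\nu_x)$ on $[0,\infty)$. We
write $\overline{f(r)}=\int f(r)\,d\nu_x(r)$, and $\Var$ and $\Cov$ denote the variance
and the covariance with respect to $\nu_x$. Since $(\rho_n-n)_+^3$ tends to zero in
measure and is bounded in $L^{6/5}_\loc$, we have $\overline p=\overline{p(r)}$.

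By Lemma \ref{lem.eff}, $p(\rho_n)-\lambda\diver\vel_n$ converges strongly in
$L^1_\loc(\Omega)$ to some function $\Pi$. Hence $p(\rho_n)-\Pi$ and
$\lambda\diver\vel_n$ generate the same Young measure, and
\begin{equation}\label{5.var}
  \int_\Omega\Var p(r)\,dx\le\int_\Omega\overline{|p(r)-\Pi|^2}\,dx
  \le\lambda^2\liminf_{n\to\infty}\|\diver\vel_n\|_{L^2(Q_n)}^2<\infty.
\end{equation}
Moreover, with $T_k(r)=\min\{r,k\}$, the weak limit of $T_k(\rho_n)\diver\vel_n$ equals
\[
  \overline{T_k(r)}\diver\vel+\lambda^{-1}\Cov(p(r),T_k(r)).
\]

\medskip\noindent{\em Step 1: Equation for the defect.}
We apply Lemma \ref{lem.ren} with $L_k$ from \eqref{A.Lk} to $(\rho_n,\vel_n)$, let
$n\to\infty$, and subtract the corresponding equation for $(\rho,\vel)$. For
nonnegative $\chi\in C_0^\infty(\R^3)$, this gives
\begin{align*}
  \frac1\lambda\int_\Omega\chi\Cov(p(r),T_k(r))\,dx
  &=\int_\Omega\big(\overline{L_k(r)}-L_k(\rho)\big)\vel\cdot\na\chi\,dx\\
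  &\quad+\int_\Omega\chi\big(T_k(\rho)-\overline{T_k(r)}\big)\diver\vel\,dx.
\end{align*}
Let $k\to\infty$. The integrand on the left is nonnegative and nondecreasing in $k$. On
the right, dominated convergence applies, because $|L_k(r)|\le C(1+r^{5/3})$,
$0\le T_k(\rho)-\overline{T_k(r)}\le\rho$, and $\overline{r^2}\in L^1_\loc$. We obtain
\begin{equation}\label{5.defect}
  \frac1\lambda\int_\Omega\chi\Cov(p(r),r)\,dx=\int_\Omega\delta\,\vel\cdot\na\chi\,dx,
  \qquad\delta=\overline{r\log r}-\rho\log\rho\ge0.
\end{equation}

\medskip\noindent{\em Step 2: No flux from infinity.}
Let $\widehat r$ be the point of $[\rho_\infty/2,3\rho_\infty/2]$ closest to $r$, and let
$c=c(x)$ be the mean of $\widehat r$ with respect to $\nu_x$. Since $p'$ has a positive
lower bound on this interval, $\Var\widehat r\le A\Var p(r)$. By \eqref{5.var} and
\eqref{5.tail},
\[
  \overline{|r-c|^2}\le2\Var\widehat r+2\,\overline{|r-\widehat r|^2}\in L^1(\Omega).
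\]
Furthermore,
\[
  \delta\le\overline{r\log(r/c)-r+c}\le A\,\overline{\min\{|r-c|^2,|r-c|^{5/3}\}}.
\]
Hence $\delta\in L^1(\Omega)\cap L^{6/5}(\Omega)$. As $\vel-U\ee\in L^6$, it follows that
$\delta\vel\in L^1(\Omega)$.

In \eqref{5.defect}, we take $\chi=1$ in $B_R$ with $|\na\chi|\le C/R$ and let
$R\to\infty$. This gives $\Cov(p(r),r)=0$ a.e. Since $p$ is strictly increasing,
$\nu_x$ is a Dirac mass for a.e.\ $x$, and the lemma follows.
\end{proof}

This completes the proof of Proposition \ref{prop.alt}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The uniform bound is Proposition \ref{prop.drag}. Given the speed $U_0>0$, we apply
Proposition \ref{prop.alt} with some $F_0>F_*$. The resulting weak solution has drag
$\F\le F_*<F_0$. Therefore, its speed is $U_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.drag}]
(i) Since $\vel=\bm0$ in $K$, Sobolev's inequality and \eqref{1.ei} show that every weak
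solution satisfies
\[
  U^2|K|^{1/3}\le\|\vel-U\ee\|_{L^6(\R^3)}^2\le C\|\na\vel\|_{L^2}^2\le CU\F/\lambda_1.
\]
We apply Proposition \ref{prop.alt} with $U_0>C|K|^{-1/3}F_0/\lambda_1$. Then $U<U_0$,
and so $\F=F_0$. If $U$ were zero, \eqref{1.ei} would give $\vel=\bm0$ and hence $\F=0$.
Thus $U>0$.

(ii) We apply Proposition \ref{prop.alt} with $U_0$ equal to the prescribed speed,
$\lambda_1\ge1$, and $F_0=\kappa\lambda_1$, where $\kappa$ is chosen below. Then
$\|\na\vel\|_{L^2}^2\le\kappa U_0$. By \eqref{1.drag} and \eqref{5.rho},
\[
  \F\le C\lambda_1\|\na\vel\|_{L^2}+C\|\rho\|_{L^2(B_2)}\|\na\vel\|_{L^2}^2
  \le C\lambda_1\sqrt{\kappa U_0}+A_\kappa\lambda_1^{3/5},
\]
where $C$ depends only on $\Omega$ and $\bm\Phi$, and $A_\kappa$ does not depend on
$\lambda_1$. For $\kappa=4C^2U_0$, the first term on the right equals $F_0/2$. So
$\F<F_0$ for large $\lambda_1$, and the speed is $U_0$.
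\end{proof}

\appendix

\section{Auxiliary results}

We use the Bogovskii operator on John domains \cite[Theorem 5.2]{DRS10}.

\begin{lemma}[Bogovskii operator]\label{lem.bog}
Let $O\subset\R^3$ be a bounded John domain. There is a linear operator $\mathcal B$
which, for every $1<s<\infty$, maps the functions $f\in L^s(O)$ with mean zero into
$W_0^{1,s}(O;\R^3)$ and satisfies $\diver\mathcal Bf=f$ and
$\|\na\mathcal Bf\|_{L^s}\le C\|f\|_{L^s}$. The constant $C$ depends only on $s$ and on
the John constant of $O$, which is invariant under dilations.
\end{lemma}

Let $\pi,\mathbb T\in L^{6/5}(O)$ satisfy $\na\pi=\diver\mathbb T$, and denote means
over $O$ by a subscript. For $f\in L^\infty(O)$, we have
$\int_O(\pi-\pi_O)f\,dx=\int_O\mathbb T:\na\mathcal B(f-f_O)\,dx$. By duality,
\begin{equation}\label{A.necas}
  \|\pi-\pi_O\|_{L^2(O)}\le C\|\mathbb T\|_{L^2(O)},\qquad
  \|\pi-\pi_O\|_{X(O)}\le C\|\mathbb T\|_{X(O)}.
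\end{equation}

The second result is due to DiPerna and Lions \cite{DiLi89}; see also
\cite[Chapter 3]{NoSt04}.

\begin{lemma}[Renormalization]\label{lem.ren}
Let $0\le\rho\in L^2_\loc$ and $\vel\in H^1_\loc$ satisfy $\diver(\rho\vel)=0$ in an
open set. Let $L\in C([0,\infty))\cap C^1((0,\infty))$ be affine for large arguments,
with $rL'(r)\to0$ as $r\to0$. Then, in the same set,
\[
  \diver(L(\rho)\vel)+(\rho L'(\rho)-L(\rho))\diver\vel=0.
\]
\end{lemma}

This applies in particular to
\begin{equation}\label{A.Lk}
  L_k(r)=r\log\min\{r,k\}+(r-k)_+,\qquad k\ge1,
\end{equation}
for which $rL_k'(r)-L_k(r)=\min\{r,k\}$.

\end{document}
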